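\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
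\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Monopoles and ALH gravitational instantons]{Triply periodic monopoles, WZNW action, and modularity of ALH gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every ALH gravitational instanton, that is, every complete hyperk\"ahler four-manifold with a single end asymptotic to a flat cylinder $\RR_+\times T^3$, is shown to be a gauge-theoretic moduli space. It is isometric to a connected component of the moduli space of $\mathrm{SO}(3)$ monopoles on a flat three-torus which have sixteen Dirac singularities and are symmetric under $x\mapsto -x$. This proves the ALH case of the modularity conjecture. The K\"ahler class of the $L^2$ metric is expressed through tautological classes, with the positions of the singularities in the role of parabolic weights. The metric is then identified by means of the Wess--Zumino--Novikov--Witten action on the fibres of an elliptic fibration. Conversely, almost every configuration of singularities on any flat torus yields an ALH space.
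\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The geometry of gravitational instantons, the complete noncompact hyperk\"ahler four-manifolds with square integrable curvature, has developed together with gauge theory. Kronheimer \cite{Kr89} obtained all ALE spaces as hyperk\"ahler quotients of flat spaces, and ALF spaces arise from monopoles on $\RR^3$ with Dirac singularities \cite{Kr85,CK99}. By the work of Chen--Chen \cite{CC1} and Sun--Zhang \cite{SZ24} there are four further types: ALG, ALG$^*$, ALH$^*$ and ALH. The \emph{modularity conjecture}, attributed to Boalch \cite{Boa}, predicts in its general form that each gravitational instanton is a gauge-theoretic moduli space; see the introductions of \cite{FMSW,FY26}.

For ALG and ALG$^*$ spaces the conjecture names Hitchin moduli spaces. These cases are the subject of recent work of Fredrickson--Mazzeo--Swoboda--Weiss \cite{FMSW}, Dimakis--Fredrickson--Yae \cite{DFY26} and Cao \cite{Cao1,Cao2}. The doubly periodic monopoles of Cherkis--Ward \cite{CW12} are the natural candidates for ALH$^*$ spaces, which we do not consider. The ALH spaces, whose end is asymptotic to $\RR_+\times T^3$, have been constructed by gluing \cite{BM11} and by solving the Monge--Amp\`ere equation \cite{He12}, and they are classified in \cite{CC3}. To our knowledge, none of them has been realized by gauge fields on a flat space.

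We give such a realization for all of them. Let $Y=\RR^3/\Lambda$ be a flat torus and let $Z=\{\pm P_1,\dots,\pm P_8\}$ consist of sixteen distinct points. Denote by $\cN(Y,Z)$ the moduli space of irreducible $\mathrm{SO}(3)$ solutions of
\[
F_A=*d_A\Phi
\]
which have Dirac singularities of minimal charge at $Z$ and are symmetric under $x\mapsto -x$. Our main result, Theorem \ref{main}, states that \emph{every ALH gravitational instanton is isometric to a connected component of some $\cN(Y,Z)$ with its $L^2$ metric}. There is no genericity assumption. The six parameters of $Y$ and the $24$ coordinates of the $P_j$ account for the $30$ parameters of an ALH metric. Conversely, almost every $Z$ in any $Y$ produces an ALH space (Corollary \ref{converse}).

The argument has parallels with the paper of Meneses and Takhtajan \cite{MT}. They show that on moduli of parabolic bundles the critical value of the Wess--Zumino--Novikov--Witten (WZNW) action is a potential for the difference of two natural forms, and deduce that the K\"ahler class is a combination of tautological classes with coefficients given by the weights. Both parts have counterparts here. Theorem \ref{class} gives, for one of the parallel two-forms on the monopole space,
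\[
[\omega_{d\theta}]=4\pi^2\Big(f+\sum_{j=1}^8\beta_j\,c_1(\cL_j)\Big),
\]
where $f$ and $c_1(\cL_j)$ are tautological classes and $\frac12-\beta_j$ is a coordinate of $P_j$. This lets us choose the singularities so as to reproduce prescribed periods. We then evaluate the WZNW action on the fibres of an elliptic fibration of the moduli space. In rank one it is a potential for a measure comparing two Ricci-flat metrics, and Liouville's theorem forces them to agree. In rank two, written in the Cholesky coordinates used in \cite{MT}, it is a potential for the curvature energy. No asymptotic analysis of monopoles is needed.

The holomorphic side also has a precedent. Rains \cite{Ra13} identified symmetric elliptic difference equations, and their commutative limits, with sheaves on rational surfaces having a smooth anticanonical curve. The spectral construction in Section \ref{family} is a weighted rank two version of his correspondence.

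Section \ref{mono} recalls singular monopoles and their holomorphic description. Section \ref{cx} attaches to an ALH space a torus, a singular set and a family of monopoles. Section \ref{WZ} treats the WZNW action, and Section \ref{Main} contains the main theorems.

\section{Singular monopoles and difference modules}\label{mono}

\subsection{Symmetric monopoles}
Let $Y$ and $Z$ be as above, with $Y$ oriented, and put $\sigma(x)=-x$. A \emph{monopole} is a connection $A$ on an $\mathrm{SO}(3)$-bundle over $Y\setminus Z$, together with a section $\Phi$ of the adjoint bundle $\mathfrak g$, such that $F_A=*d_A\Phi$. We identify $\mathfrak{so}(3)$ with $\mathfrak{su}(2)$ and take traces in $\CC^2$. For a constant one-form $u$ on $Y$ put
\[
\varpi_u=dy\wedge u+*u\qquad\text{on } Y\times\RR_y.
\]
The monopole equation says that $\bA=A+\Phi\,dy$ satisfies $F_{\bA}\wedge\varpi_u=0$ for all $u$. Thus $\bA$ is anti-self-dual for the orientation $dy\wedge\mathrm{vol}_Y$. All objects on $Y\times\RR$ will be independent of $y$.

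At each point of $Z$ we require a Dirac singularity of minimal charge, in the sense of Kronheimer \cite{Kr85}. Let $r$ be the distance to the point and let $\vartheta$ be the connection form of the Hopf map $\CC^2\setminus\{0\}\to\RR^3\setminus\{0\}$. Then $A+2r\Phi\,\vartheta$ is an $S^1$-invariant instanton on a punctured ball in $\CC^2$. It is required to extend smoothly over $0$, with $S^1$ acting on the fibre there by rotations of weight one. Connections, gauge transformations and families of them are always assumed smooth in these \emph{Hopf charts}. Consequently infinitesimal gauge transformations are bounded, and
\begin{equation}\label{bounds}
|\Phi|=O(r^{-1}),\qquad |F_A|=O(r^{-2}),\qquad |a|=O(r^{-1/2})
\end{equation}
for every variation $a$ of $\bA$.

\begin{definition}
A monopole is \emph{symmetric} if $\sigma$ is lifted to an involution of the bundle which is the identity over the eight fixed points, and $\sigma^*A=A$, $\sigma^*\Phi=-\Phi$. It is \emph{irreducible} if $\mathfrak g$ has no nonzero $\bA$-parallel section. The space $\cN=\cN(Y,Z)$ consists of the isomorphism classes of irreducible symmetric monopoles, on bundles of all topological types.
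\end{definition}

\begin{proposition}\label{dim}
The space $\cN$ is a smooth manifold of real dimension four. Its $L^2$ metric is hyperk\"ahler, with parallel two-forms
\begin{equation}\label{forms}
\omega_u(a,a')=-\int_{Y\times[0,1]}\tr(a\wedge a')\wedge\varpi_u .
\end{equation}
\end{proposition}

\begin{proof}
In the Hopf charts $\mathcal D=d_{\bA}^*\oplus d_{\bA}^+$ becomes, up to a scalar factor, the deformation operator of a smooth instanton, so the usual elliptic theory applies \cite{Pa98}. By \eqref{bounds} one may integrate by parts. The monopole equation is then the hyperk\"ahler moment map, and the Weitzenb\"ock formula shows that $\mathcal D$ is onto at an irreducible solution. So $\cN$ is a smooth hyperk\"ahler quotient near each point with trivial stabilizer (cf. \cite{Fo16}). Its tangent space is $(\ker\mathcal D)^\sigma$, and \eqref{forms} may be evaluated on any representatives of tangent vectors.

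Suppose that a symmetric monopole has a nontrivial automorphism. Its axis is a parallel real line subbundle of $\mathfrak g$ preserved by $\sigma$, and so defines a character of $\Lambda\rtimes\langle\sigma\rangle$. This character is trivial on all point reflections, and these generate the group. Hence the axis has a parallel section and the monopole is reducible.

The index of $\mathcal D$ is a sum of local contributions from $Z$, and a singularity of minimal charge contributes $2$; see \cite{Pa98} and \cite[Section 5]{CH11}. So the index is $32$. The involution permutes $Z$ freely, and the Atiyah--Bott formula computes its trace on the index from the eight fixed points. At each of them $\sigma$ acts by $-1$ on $\Lambda^1\RR^4\otimes\mathfrak g$ and by $+1$ on $(\Lambda^0\oplus\Lambda^+)\otimes\mathfrak g$, which contributes $(-12-12)/8=-3$. Therefore $\dim\cN=(32-24)/2=4$.
\end{proof}

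\subsection{Difference modules}\label{KH}
Every flat three-torus can be written as $Y=(\RR/\ZZ)_\theta\times T$, where $T$ is an elliptic curve with a holomorphic one-form $dz$, and the metric is
\begin{equation}\label{metric}
dt^2+|dz|^2,\qquad dt=\ell\,d\theta+\re(\lambda\,dz),\qquad \ell>0,\ \lambda\in\CC .
\end{equation}
We orient $Y$ by $(t,\re z,\im z)$. Then $\xi=y+it$ and $z$ are local complex coordinates on $Y\times\RR$, the K\"ahler form is $\varpi_{dt}$, and $\varpi_{dz}=d\xi\wedge dz$. We give $\cN$ the complex structure that multiplies $a^{0,1}$ by $i$. Its K\"ahler form is $\omega_{dt}$, the form $\omega_{dz}$ is holomorphic, and $\omega_{dt}^2=\frac12\omega_{dz}\wedge\overline{\omega_{dz}}$.

\begin{definition}
A \emph{difference module} is a family of rank two bundles $V_s$ on $T$, $s\in\RR$, with a common generic fibre, together with a line bundle $L$ of degree zero and a map $\psi$ of generic fibres inducing isomorphisms $V_{s+1}\to V_s\otimes L$. Near $z\in T$ the bundle $V_s$ must be locally constant in $s$, unless $(s,z)$ lies over $Z$. In that case its two one-sided limits must differ at $z$ by a modification of length one.

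The module is \emph{stable} if for each $\psi$-invariant line in the generic fibre the corresponding subbundles $K_s\subset V_s$ satisfy
\begin{equation}\label{stab}
\int_{-1/2}^{1/2}(2\deg K_s-\deg V_s)\,ds<0 .
\end{equation}
\end{definition}

The bundles $\PP(V_s)$, glued by $\psi$, form a $\PP^1$-bundle on $Y\setminus Z$. Its pull-back to $(Y\setminus Z)\times\RR$ is holomorphic, and its pull-backs to the Hopf charts extend holomorphically and equivariantly over the origin. We use the following Kobayashi--Hitchin correspondence. It is due to Charbonneau--Hurtubise \cite{CH11} for $\lambda=0$ and trivial $L$, and to Mochizuki \cite{Mo20} in general.
\begin{quote}
\emph{The $\PP^1$-bundle of a stable difference module has a unique reduction to $\mathrm{SO}(3)$ which is smooth in the Hopf charts and whose Chern connection is anti-self-dual. This connection is an irreducible monopole.}
\end{quote}
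To compare \eqref{stab} with analytic stability, let $F$ be the curvature on $Y\setminus Z$ of the line bundle $\Hom(V/K,K)$. Its analytic degree is $\frac{i}{2\pi}\int_YF\wedge dt$. Integrability and Stokes' theorem give $\int_YF\wedge dz=0$. By \eqref{metric} the degree is therefore $\ell$ times the integral in \eqref{stab}.

The linearization of the equation for the reduction is the invertible operator $d_{\bA}^*d_{\bA}$. By the implicit function theorem, a holomorphic family of stable modules gives a smooth family of monopoles.

\section{The complex analytic theory of ALH spaces}\label{cx}

\subsection{Compactifications and periods}\label{compact}
Let $(M,\omega_1,\omega_2,\omega_3)$ be an ALH gravitational instanton. The two-tori in its end span a subgroup $\Lambda_0\cong\ZZ^3$ of $H_2(M,\ZZ)$. Given a primitive $e\in\Lambda_0$, rotate the triple so that $\omega=\omega_1$ has positive period on $e$ and $\Omega=\omega_2+i\omega_3$ has period zero. The model end is then biholomorphic to the product of a punctured disc and an elliptic curve of class $e$. We use two known facts \cite{CC1,CC3}; for the first see also \cite[Section 3]{HHN} and \cite{CW26}.
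\begin{enumerate}
\item[(a)] In this complex structure $M=S\setminus D$, where $S$ is a rational elliptic surface with a section, $D$ is a smooth fibre, the fibres in $M$ have class $e$, and $\operatorname{div}\Omega=-D$.
\item[(b)] No class of square $-2$ in $H_2(M,\ZZ)$ has all three periods equal to zero.
\end{enumerate}
We write $b:M\to\CC$ for the elliptic fibration and $\Sigma_b$ for its scheme-theoretic fibres.

With the negative of the intersection form,
\[
Q=H_2(M,\ZZ)/\Lambda_0=D^\perp/\ZZ D
\]
is the root lattice $E_8$. The periods of $\Lambda_0$ form a lattice in $\RR^3$. If $\TT$ is the quotient torus, the periods define a homomorphism $\chi:Q\to\TT$, and by (b) its kernel contains no root. Primitive classes $\pm e$ correspond to circle subgroups $C_e\subset\TT$. By the residue formula, the period of $\Omega$ on $v\in Q$ is, modulo periods of $\Lambda_0$, the Abel--Jacobi image of the divisor class $v|_D$. Hence
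\begin{equation}\label{AJ}
v|_D=0\ \text{in }\mathrm{Pic}(D)\quad\Longleftrightarrow\quad\chi(v)\in C_e .
\end{equation}

\subsection{The choice of a conic bundle}
The $2160$ vectors of norm $4$ generate $Q$. They fall into $135$ classes modulo $2Q$, called \emph{frames}, each consisting of eight orthogonal pairs $\pm v_j$ \cite{CS}.

\begin{lemma}\label{lattice}
There are a frame and a primitive $e\in\Lambda_0$ such that $\chi(v_j)\notin C_e$ for $j=1,\dots,8$.
\end{lemma}

\begin{proof}
We first find a frame whose image misses $0$ and at least one point of order two. Suppose that $\chi(Q)$ misses a point of order two. The kernel of $\chi$ has no roots, so it has at most $240$ vectors of norm $4$, this being the kissing number in dimension eight \cite{CS}. It meets at most $120$ frames, and any other frame will do.

Suppose instead that $\chi(Q)$ contains all seven points of order two, and let $x$ be one of them. The finitely generated group $\chi(Q)/\langle x\rangle$ has an element of order two, so it maps onto $\ZZ/2$. The resulting map $Q\to\ZZ/2$ is nonzero on some vector of norm $4$, hence on its whole frame. The image of that frame misses $0$ and $x$.

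Now put $x_j=\chi(v_j)$. A point of infinite order lies on at most one circle subgroup. A point of order $k$ lies on $C_e$ exactly when $e$ reduces to one specified point of $\PP^2(\ZZ/k)$. Let $n$ be a multiple of $4$ and of all the finite orders of the $x_j$. Every point of $\PP^2(\ZZ/n)$ comes from infinitely many primitive $e$, so it suffices to find one that no torsion point $x_j$ excludes.

Let $a\le6$ be the number of distinct $x_j$ of order two. These leave a set $\Pi\subset\PP^2(\ZZ/n)$, the preimage of $7-a$ points of $\PP^2(\ZZ/2)$. Consider one of the at most $8-a$ other torsion points. If its order is divisible by $4$, it excludes at most the fraction $1/(4(7-a))$ of $\Pi$, since $\#\PP^2(\ZZ/4)=28$. Otherwise its order has an odd prime factor, and by the Chinese remainder theorem it excludes at most the fraction $1/13$. Both fractions are smaller than $1/(8-a)$, so some point of $\Pi$ remains.
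\end{proof}

A conic bundle $p:S\to\PP^1$ restricts to a double cover $q:D\to\PP^1$. We call $p$ \emph{transverse} if no singular fibre lies over a branch point of $q$.

\begin{lemma}\label{conic}
For $e$ as in Lemma \ref{lattice}, the surface $S$ has a transverse conic bundle.
\end{lemma}

\begin{proof}
By \eqref{AJ}, no vector of the frame is trivial on $D$. Lift one of them to $v\in D^\perp$, let $O$ be the class of a section, and put $f=v+2O+(2-v\cdot O)D$. Then $f^2=0$ and $f\cdot D=2$. Moreover
\begin{equation}\label{mod2}
2G-f\equiv v \pmod{2Q}\qquad\text{whenever } G\cdot D=1 .
\end{equation}

Any class with $f^2=0$ and $f\cdot D=2$ is effective by Riemann--Roch. If $f\cdot C<0$ for a $(-2)$-curve $C$, reflect $f$ and the frame in $C$. This lowers the degree of $f$ with respect to an ample class. It preserves \eqref{mod2}, and it preserves restrictions to $D$ because $C\cap D=\emptyset$. After finitely many steps $f\cdot C\ge0$ for all $(-2)$-curves.

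If $G$ is a $(-1)$-curve, then $2G-f$ is nonzero in $Q$ by \eqref{mod2}. Hence $-4-4f\cdot G=(2G-f)^2<0$, and $f\cdot G\ge0$. There are no other negative curves, so $f$ is nef. A nef class with $f^2=0$ and $K_S\cdot f=-2$ is the fibre class of a conic bundle $p$.

Contract $S$ to a $\PP^1$-bundle, and let $G_1,\dots,G_8$ be the total transforms of the exceptional curves. Each $G_j$ meets $D$ in one point $z_j$. The class $2G_j-f$ has norm $4$ and belongs to the frame by \eqref{mod2}. So $2z_j$ is not a fibre of $q$, which proves transversality.
\end{proof}

\subsection{The spectral coordinate and the torus}
\begin{definition}
\emph{Admissible data} $(S,D,\Omega,p,\alpha)$ consist of a rational elliptic surface $S$ with a section, a smooth fibre $D$, a two-form with $\operatorname{div}\Omega=-D$, a transverse conic bundle $p$, and a class $\alpha\in H^2(M,\RR)$ which is positive on every compact curve of $M=S\setminus D$.
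\end{definition}

Fix admissible data, and let $f$ be the fibre class of $p$. Put $T=D$, with origin at a ramification point of $q$, so that the deck involution is $\sigma(z)=-z$.

Since $D$ is anticanonical, $S$ is obtained from a $\PP^1$-bundle by blowing up points of $D$. By transversality each singular fibre of $p$ is then a chain, with a $(-1)$-curve at each end and $(-2)$-curves in between. Choose a contraction $S\to\bar S$ to a $\PP^1$-bundle that keeps one end of each chain, and define $G_j$ and $z_j$ as above. The $G_j$ in one fibre are nested. We number them consecutively, so that the differences $G_j-G_{j+1}$ are the $(-2)$-curves of that fibre. They share the same point $z_j$, and therefore $z_j\ne-z_k$ for all $j,k$.

In the ruled surface $\bar S\times_{\PP^1}T$ the preimage of $D$ consists of two sections, the diagonal $\Delta$ and $\Delta'=\sigma\Delta$. Their difference has degree zero on the fibres. So there are a line bundle $L$ on $T$ and a rational section $w$ of its pull-back with divisor $\Delta-\Delta'$. On $\widetilde M=M\times_{\PP^1}T$ we get
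\begin{equation}\label{divw}
\operatorname{div}w=\sum_{j=1}^8(G_j^+-G_j^-),
\end{equation}
where $G_j^\pm$ is the copy of $G_j$ over $\pm z_j$. In local trivializations of $L$ the section $w$ has the following properties.
\begin{enumerate}
\item[(i)] The product $w\,\sigma^*w$ is a unit pulled back from $T$, since its divisor is zero.
\item[(ii)] Over each ramification point $w$ is constant. Indeed, in a suitable base coordinate $x$ and fibre coordinate $\eta$ the curve $D$ is $\eta^2=x$, and $w=(\eta-\sqrt x)/(\eta+\sqrt x)$.
\item[(iii)] Over a small disc $U\subset T$ avoiding the $\pm z_j$ and the ramification points, $w$ identifies $\widetilde M$ with $U\times\CC^*$. As $b$ has a simple pole on $D$,
\[
b=c_+(z)w+c_0(z)+c_-(z)w^{-1},\qquad c_\pm(z)\ne0 .
\]
In particular the product of the two roots $w_1,w_2$ does not depend on $b$.
\end{enumerate}
The formula in (ii) also shows that, for any holomorphic one-form $dz\neq0$ on $T$, the form $dz\wedge d\log w$ has the same divisor as the pull-back of $\Omega$. We normalize $dz$ by
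\begin{equation}\label{Omega}
\Omega=4\pi i\,\epsilon\,dz\wedge d\log w,
\end{equation}
where $\epsilon=\pm1$ is a universal sign, specified in the proof of Theorem \ref{embed}.

Consider the exact sequence $H^2(S,\RR)\to H^2(M,\RR)\to H^1(D,\RR)\to0$. The residues of $\re\Omega$ and $\im\Omega$ span $H^1(D,\RR)$. The classes $D,f,G_1,\dots,G_8$ form a basis of $H^2(S,\RR)$, and $D$ vanishes on $M$. Since $\alpha$ is positive on a fibre, we can write
\begin{equation}\label{alpha}
\alpha=8\pi^2\ell\,\kappa+\re(\lambda[\Omega]),\qquad
\kappa=\frac f2+\sum_{j=1}^8\beta_j\Big(G_j-\frac f2\Big),
\end{equation}
with $\ell>0$, $\lambda\in\CC$ and $\beta_j\in\RR$. Here $\kappa\cdot\Sigma_b=1$, and $\kappa$ is positive on compact curves because $\Omega$ vanishes on them.

A chain of $(-2)$-curves in a fibre of $p$ is a proper subcurve of some $\Sigma_b$, and $\kappa\cdot(G_j-G_k)=\beta_k-\beta_j$. Hence
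\begin{equation}\label{alcove}
0<\beta_k-\beta_j<1\qquad\text{if } j<k\text{ and } z_j=z_k .
\end{equation}
We now take $Y=(\RR/\ZZ)\times T$ with the metric \eqref{metric}, and put
\[
P_j=\big(\tfrac12-\beta_j,\;z_j\big).
\]
By \eqref{alcove} the sixteen points $\pm P_j$ are distinct.

\subsection{A family of difference modules}\label{family}
Define divisors on $M$ by
\[
B_s=\sum_{j=1}^8\lfloor\beta_j+\tfrac12+s\rfloor\,G_j,
\qquad\text{so that}\qquad \int_{-1/2}^{1/2}B_s\,ds=\sum_{j=1}^8\beta_jG_j,
\]
and put $d_s=B_s\cdot\Sigma_b$. The map $\nu=(p,b):M\to\PP^1\times\CC$ is proper and has degree two. It contracts exactly the chains of $(-2)$-curves in the fibres of $p$.

\begin{lemma}\label{vanish}
The sheaves $R^1\nu_*\cO(\pm B_s)$ and $R^1\nu_*\cO(B_s-B_{s'})$ vanish. The sheaf $\cU_s=\nu_*\cO(B_s)$ is locally free of rank two and generates $\cO(B_s)$. Its restriction to $\PP^1\times\{b\}$ is $p_*\cO_{\Sigma_b}(B_s)$.
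\end{lemma}

\begin{proof}
By \eqref{alcove}, $B_s$ has nonnegative degree on each contracted curve, and total degree at most one on each chain $R$. So each of the listed line bundles has degree at least $-1$ on every connected subchain. This remains true after twisting by $\cO(-kR)$, $k\ge0$, and it implies that $H^1$ on $R$ vanishes. The theorem on formal functions gives the first assertion.

A relatively nef line bundle on a resolution of a rational singularity is relatively generated \cite{Li69}. Since $K_M$ is trivial, Grothendieck duality and $R^1\nu_*\cO(\pm B_s)=0$ give $\mathcal{E}xt^k(\cU_s,\cO)=0$ for $k>0$. So $\cU_s$ is locally free. The last assertion follows by pushing forward $0\to\cO(B_s)\to\cO(B_s)\to\cO_{\Sigma_b}(B_s)\to0$.
\end{proof}

Let $\Gamma\subset\PP^1\times M$ be the graph of $p$. Evaluation gives an exact sequence
\begin{equation}\label{univ}
0\to\cW_s\to(\mathrm{id}\times b)^*\cU_s\to\cO_\Gamma\otimes\cO(B_s)\to0 .
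\end{equation}
As $\Gamma$ is a smooth divisor, flat over $M$, the kernel $\cW_s$ is a vector bundle. Its restriction to $\PP^1\times\{m\}$ is
\[
W_s=p_*\big(\cI_m(B_s)\big),\qquad \deg W_s=d_s-3,
\]
where $\cI_m\subset\cO_\Sigma$ is the ideal of $m$ in the fibre $\Sigma$ through $m$. When $B_s$ increases by $G_j$, the bundle $W_s$ is enlarged at $q(z_j)$ by length $G_j\cdot\Sigma=1$.

Let $\cV_s$ be the bundle on $T\times M$ which equals $q^*\cW_s$ near the $z_j$, equals $q^*\cW_{-s}$ near the $-z_j$, and equals both elsewhere. Its restriction $V_s$ to $T\times\{m\}$ is the direct image from $\widetilde M$ of the pull-back of $\cI_m$, twisted by
\[
\sum_{j=1}^8\Big(\lfloor\beta_j+\tfrac12+s\rfloor\,G_j^++\lfloor\beta_j+\tfrac12-s\rfloor\,G_j^-\Big).
\]
By \eqref{divw}, multiplication by $w$ is an isomorphism $\psi:V_{s+1}\to V_s\otimes L$, and comparing degrees gives $\deg L=0$. We have obtained a holomorphic family of difference modules with singular set $Z=\{\pm P_j\}$.

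The identifications $\sigma^*V_s=V_{-s}$ are projectively compatible with $\psi$ by (i), so they lift $\sigma$ to the $\PP^1$-bundle over $Y\setminus Z$. At the four fixed points with $\theta=0$ the lift is the identity, because $V_s$ is a pull-back by $q$ near the ramification points. At the four with $\theta=\frac12$ it is induced by $w$, which acts there as a scalar by (ii).

\begin{proposition}\label{stable}
For every $m\in M$ the difference module $(V_s,\psi)$ is stable.
\end{proposition}

\begin{proof}
Let $K_s\subset V_s$ come from a $\psi$-invariant line. Suppose first that this line is not $\sigma$-invariant. Then the map $K_s\otimes\sigma^*K_{-s}\to\det V_s$ is nonzero, and it vanishes at the ramification points. So $\deg K_s+\deg K_{-s}<\deg V_s$, which gives \eqref{stab}.

Otherwise the line descends to $\PP^1$ and defines line subbundles $N_s\subset W_s$. We have
\[
\deg K_s=\deg N_s+\deg N_{-s},\qquad \deg V_s=\deg W_s+\deg W_{-s}.
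\]
Let $\cJ\subset\cO_\Sigma$ be the sum of the images of $p^*N_s\otimes\cO(-B_s)$ for $|s|\le\frac12$, and let $C$ be its support cycle. By (iii), $w$ generically generates the algebra $q^*p_*\cO_\Sigma$, so $N_s$ is generically a $p_*\cO_\Sigma$-submodule. Hence $C\cdot f=1$, and $C'=\Sigma-C$ is a nonzero effective divisor.

The saturation of $\cJ$ in $\cO_\Sigma$ is $\cO_C(-C')$. By Zariski's lemma $C^2<0$, and so
\[
\chi(\cJ)\le\chi\big(\cO_C(-C')\big)=-\tfrac12C^2-C\cdot C'=\tfrac12C^2\le-1 .
\]
Locally over $\PP^1$, the sheaf $\cJ(B_s)$ is a quotient of a sum of bundles $\cO(B_s-B_{s'})$. By Lemma \ref{vanish}, $R^1p_*\cJ(B_s)=0$, and $p_*\cJ(B_s)$ is a line bundle containing $N_s$. It follows that
\[
\deg N_s\le\chi\big(\cJ(B_s)\big)-1\le B_s\cdot C-2 .
\]
Integrating, and using $\deg W_s=d_s-3$ and $C\cdot f=1$, we find
\[
\int_{-1/2}^{1/2}(2\deg N_s-\deg W_s)\,ds\le-1+\sum_j\beta_j(2G_j\cdot C-1)=2(\kappa\cdot C-1).
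\]
The right-hand side equals $-2\kappa\cdot C'$, which is negative.
\end{proof}

By Section \ref{KH} each $m\in M$ determines an irreducible monopole, and by uniqueness this monopole is symmetric. We obtain a holomorphic map
\[
\Psi:M\to\cN(Y,Z).
\]

\section{The WZNW action}\label{WZ}

In this section $M=S\setminus D$ and $\Omega$ are as above, and we consider K\"ahler forms satisfying
\begin{equation}\label{MA}
\omega^2=\tfrac12\,\Omega\wedge\bar\Omega .
\end{equation}
Let $X$ be the holomorphic vector field with $\iota_X\Omega=db$. It is tangent to the fibres of $b$, and on a smooth fibre $X=\del_\zeta$ for a flat coordinate $\zeta$. By \eqref{MA}, $|X|$ is a constant multiple of $|db|$.

\subsection{The abelian action and uniqueness}
For a scalar metric $e^\phi$ the WZNW density is $i\del\phi\wedge\delb\phi$. Uniqueness theorems for asymptotically cylindrical metrics are proved in \cite{HHN,CC3}. We need a version that assumes only completeness. The use of fibrewise translations in its first step goes back to \cite{GW00,He12}.

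\begin{proposition}\label{unique}
Let $\omega$ and $\omega'$ be complete cohomologous K\"ahler forms on $M$ satisfying \eqref{MA}. Then $\tau^*\omega'=\omega$ for a biholomorphism $\tau$ preserving $b$ and $\Omega$.
\end{proposition}

\begin{proof}
Let $\mathsf a>0$ be the common area of the fibres. For a $\delb$-closed $(0,1)$-form $\gamma$, the function $l(\gamma)=\int_{\Sigma_b}\gamma\wedge d\zeta$ is entire, being the coefficient of the $\delb$-closed current $b_*(\gamma\wedge\Omega)$. We have $H^1(M,\cO)=H^0(\CC,R^1b_*\cO)$, and $R^1b_*\cO$ is a line bundle. So $\gamma$ is $\delb$-exact if $l(\gamma)=0$.

For an entire function $g$, the time-one flow $\tau_g$ of $g(b)X$ preserves $b$ and $\Omega$. By Cartan's formula $\tau_g^*\omega'-\omega'=d\eta_g$, where $\eta_g$ is real and
\[
\eta_g^{0,1}=g\int_0^1\iota_X\tau_{sg}^*\omega'\,ds,\qquad l(\eta_g^{0,1})=-\mathsf a\,g .
\]
Write $\omega'-\omega=d\eta$ with $\eta$ real, and take $g=l(\eta^{0,1})/\mathsf a$. After replacing $\omega'$ by $\tau_g^*\omega'$, we have $\omega'=\omega+i\del\delb\phi$ for a real function $\phi$.

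Consider the action of $e^\phi$ on the fibres,
\[
\cS_0(b)=\int_{\Sigma_b}i\del\phi\wedge\delb\phi=\int_{\Sigma_b}\phi\,(\omega-\omega').
\]
Let $\mu$ and $\mu^{-1}$ be the eigenvalues of $\omega'$ relative to $\omega$. As currents on $\CC$,
\begin{equation}\label{potential}
i\del\delb\cS_0=-b_*(\omega'-\omega)^2=b_*\big((\mu+\mu^{-1}-2)\,\omega^2\big)\ge0 .
\end{equation}

Both metrics are complete and Ricci-flat, and $\log|b|$ is positive and harmonic outside a compact set. The Cheng--Yau estimate \cite{CY75} on unit balls gives $|db|\le C|b|\log|b|$ for large $|b|$, in either metric.

Since $\Omega$ has a simple pole on $D$, the flat tori $(\Sigma_b,|b|^2|d\zeta|^2)$ converge as $b\to\infty$. On these tori $\omega$ and $\omega'$ have mass $\mathsf a$ and density at most $C|X|^2|b|^{-2}\le C\log^2|b|$. Represent $\phi|_{\Sigma_b}$ by the Green function, which has a logarithmic singularity, and split the integral at distance $1/\log|b|$. This shows that the oscillation of $\phi$ on $\Sigma_b$ is $O(\log\log|b|)$, and therefore so is $\cS_0(b)$.

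A subharmonic function on $\CC$ with this growth is constant. By \eqref{potential}, $\mu\equiv1$.
\end{proof}

\subsection{Cholesky coordinates and the curvature energy}
The next statement also follows from a recent general theorem of Ozuch \cite{Oz26}. The rank two action gives a short direct proof.

\begin{proposition}\label{energy}
If $\omega$ satisfies \eqref{MA} and $|db|\le C(1+|b|)$, then its curvature is square integrable.
\end{proposition}

\begin{proof}
Outside a compact set $X$ has no zeros. Complete it locally to a holomorphic frame in which the metric $h$ has determinant one, and write the Cholesky decomposition
\[
h=\begin{pmatrix}1&0\\ \bar\gamma&1\end{pmatrix}
\begin{pmatrix}e^{\phi}&0\\0&e^{-\phi}\end{pmatrix}
\begin{pmatrix}1&\gamma\\0&1\end{pmatrix},\qquad e^\phi=|X|^2 .
\]
As in \cite[Section 4]{MT}, the kinetic and topological terms of the WZNW density combine into a sum of squares,
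\[
\varrho=i\del\phi\wedge\delb\phi+ie^{2\phi}\,\del\bar\gamma\wedge\delb\gamma .
\]
The two terms are the squares of the components of $\nabla X/|X|$ along $X$ and orthogonal to $X$. So $\varrho$ is independent of the frame, and $0\le\varrho\le C|\nabla X|^2|X|^{-2}\omega$.

The Bott--Chern formula \cite{BC65,PT14} gives $i\del\delb\varrho=4\pi^2c_2(h)$. Thus, for large $|b|$, the action $\cS(b)=\int_{\Sigma_b}\varrho$ is a potential for $4\pi^2b_*c_2(h)$. Integration against a cut-off at scale $R$, followed by the coarea formula, yields
\[
\int_{|b|\le R}c_2(h)\le C+\frac C{R^2}\int_{R\le|b|\le2R}\cS\,d^2b
\le C+\frac C{R^2}\int_{|b|\le2R}|\nabla X|^2\,\omega^2 .
\]
Bochner's formula reads $\Delta|X|^2=2|\nabla X|^2$. A second cut-off, again a function of $b$, gives
\[
\int_{|b|\le2R}|\nabla X|^2\,\omega^2\le\frac C{R^2}\int_{|b|\le4R}|db|^4\,\omega^2
\le C\int_{|b|\le4R}|db|^2\,\omega^2\le CR^2 .
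\]
The last step is the coarea formula, the fibres having constant area. Hence $\int_Mc_2(h)<\infty$. For a Ricci-flat metric $c_2(h)$ is a positive multiple of $|\mathrm{Rm}|^2\omega^2$.
\end{proof}

\section{Main results}\label{Main}

Fix admissible data, and let $\Psi:M\to\cN(Y,Z)$ be the map of Section \ref{family}.

\subsection{The holomorphic symplectic form}
\begin{theorem}\label{embed}
The map $\Psi$ is a biholomorphism onto a connected component of $\cN(Y,Z)$, and $\Psi^*\omega_{dz}=\Omega$. The metric $\Psi^*\omega_{dt}$ is complete, and for a fixed $m_0\in M$ it satisfies
\begin{equation}\label{growth}
\log^+|b(m)|\le C\big(1+\operatorname{dist}(m,m_0)\big).
\end{equation}
\end{theorem}

\begin{proof}
It suffices to compute $\Psi^*\omega_{dz}$ at a general point $m$. Take a small disc about $p(m)$, with preimage $U\sqcup\sigma U$ in $T$. Over $U$ the module is the sum of the eigenlines of $\psi$, with eigenvalues $w_1,w_2$, where $w_1$ belongs to the sheet through $m$.

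Let $v\in T_mM$ be tangent to $\Sigma$. The corresponding variation of $\cI_m$ is represented by a $(0,1)$-form $\gamma$ supported in that sheet, with $\int\gamma\wedge\eta=\pm2\pi i\,\eta(v)$ for every holomorphic one-form $\eta$ on the sheet. So the Dolbeault class of $d\Psi(v)$ is represented by $\operatorname{diag}(\gamma/2,-\gamma/2)$ over $U$, its $\sigma$-image over $\sigma U$, and zero elsewhere. By \eqref{bounds} and Stokes' theorem, $\omega_{dz}$ depends only on Dolbeault classes.

Let $v'\in T_mM$ be arbitrary. Over $U$, let $\operatorname{diag}(g,-g)$ be the diagonal part of the $d\bar\xi$-component of $d\Psi(v')$. On functions independent of $y$ we have $\del_{\bar\xi}=\frac i2\del_t$. Hence the variation $\delta$ of the monodromy along the $t$-circle over a fixed $z$ satisfies
\[
2i\oint g\,dt=\pm\tfrac12\,\delta\log(w_1/w_2)=\pm\,\delta\log w_1,
\]
where we used (iii). Insert this into \eqref{forms}, with $d\bar\xi\wedge d\xi=2i\,dy\wedge dt$. The two discs contribute equally, and
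\[
\Psi^*\omega_{dz}(v,v')=\pm2\int_U\gamma\wedge(\delta\log w_1)\,dz=\pm4\pi i\,(dz\wedge d\log w)(v,v').
\]
The final sign depends only on conventions, and we take it as $\epsilon$ in \eqref{Omega}. Thus $\Psi^*\omega_{dz}=\Omega$. By Proposition \ref{dim}, $\Psi$ is a local biholomorphism.

Suppose that $m$ and $m'$ lie on smooth fibres and $\Psi(m)=\Psi(m')$. Since $V_0=q^*W_0$, the resulting $\sigma$-equivariant isomorphism $\PP(V_0)\cong\PP(V_0')$ descends to $\PP^1$. It lifts to an isomorphism $W_0\cong W_0'$, because these bundles have the same degree. This isomorphism conjugates $\psi$ to $c\,\psi'$ for a meromorphic function $c$. By (iii) we have $c^2=1$, and then $c=1$ by (ii). So $m$ and $m'$ lie on the same fibre $\Sigma$, and the isomorphism is $p_*\cO_\Sigma$-linear. Hence $\cI_m\cong\cI_{m'}$ and $m=m'$. A local diffeomorphism that is injective on a dense open set is injective, so $\Psi$ is an open embedding.

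Along a $t$-circle, the logarithmic derivative of the norm of a holomorphic section of $\mathfrak g\otimes\CC$ is bounded by $C|\Phi|$. Therefore $\big|\log|w_1/w_2|\big|\le C\oint|\Phi|\,dt$. By (iii), the left-hand side is $2\log|b|+O(1)$ on a fixed small disc, for large $|b|$. Integration over that disc gives
\[
\log^+|b|\le C\big(1+\|\Phi\|_{L^2(Y)}\big).
\]
The function $\|\Phi\|_{L^2(Y)}$ is finite by \eqref{bounds}. It is gauge invariant, and so it is Lipschitz for the $L^2$ metric. This proves \eqref{growth}. Since $b$ is proper, the metric is complete, and the open set $\Psi(M)$ is a whole component.
\end{proof}

\subsection{The K\"ahler class and tautological classes}
Put $\cL_j=\cO(2G_j-f)$.

\begin{theorem}\label{class}
In $H^2(M,\RR)$,
\[
[\Psi^*\omega_{d\theta}]=4\pi^2\Big(f+\sum_{j=1}^8\beta_j\,c_1(\cL_j)\Big)=8\pi^2\kappa .
\]
Consequently $[\Psi^*\omega_{dt}]=\alpha$.
\end{theorem}

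\begin{proof}
Using a partition of unity on $M$, extend the family of connections $A$ to a connection $\mathbb A$ over $M\times(Y\setminus Z)$, with $\mathbb A+2r\Phi\,\vartheta$ smooth in the Hopf charts. Let $\FF$ be its curvature. Then $\mathbb A+\Phi\,dy$ has curvature $\widehat\FF=\FF+d_{\mathbb A}\Phi\wedge dy$. The mixed component of $\widehat\FF$ represents $d\Psi$, and the component along $Y\times\RR$ has zero wedge product with $\varpi_u$. So \eqref{forms} is the fibre integral
\[
\Psi^*\omega_u=\int_{Y\times[0,1]}\tfrac12\tr\widehat\FF^2\wedge\varpi_u
=\int_Y\Big(\tfrac12\tr\FF^2\wedge u-d\tr(\Phi\FF)\wedge*u\Big).
\]

Integrate over a two-cycle in $M$, after removing balls of radius $\varepsilon$ about $Z$. The component of $\FF$ along $M$ is bounded. By \eqref{bounds}, the second term gives a boundary integral of size $O(\varepsilon)$, while the first term is $O(r^{-2})$ and hence integrable. On the slice $\theta=s$ the form $\frac12\tr\FF^2$ represents $\pi^2(c_1^2-4\ch_2)(\cV_s)$. For $u=d\theta$, Fubini's theorem gives
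\begin{equation}\label{slices}
[\Psi^*\omega_{d\theta}]=\pi^2\int_{-1/2}^{1/2}ds\int_T(c_1^2-4\ch_2)(\cV_s).
\end{equation}

Let $H$ be the class of a point of $\PP^1$. In \eqref{univ} the middle term has Chern character $2+(d_s-2)H$, and $[\Gamma]=H+f$. Hence
\[
c_1(\cW_s)=(d_s-3)H-f,\qquad \int_{\PP^1}\ch_2(\cW_s)=f-B_s .
\]
In $K$-theory $\cV_s+\cV_{-s}=q^*(\cW_s+\cW_{-s})$. Also $\cV_{-s}=\sigma^*\cV_s$, and $\sigma$ acts trivially on the even real cohomology of $T\times M$, because $M$ has no odd cohomology. So $\ch\cV_s=\frac12q^*(\ch\cW_s+\ch\cW_{-s})$, and
\[
\int_T(c_1^2-4\ch_2)(\cV_s)=\sum_{\pm}\big(4B_{\pm s}-2(d_{\pm s}-1)f\big).
\]
The mean values of $B_{\pm s}$ and $d_{\pm s}$ are $\sum\beta_jG_j$ and $\sum\beta_j$. Thus \eqref{slices} equals $8\pi^2\kappa$.

Finally, $\omega_u$ is linear in $u$, so $\omega_{dt}=\ell\,\omega_{d\theta}+\re(\lambda\,\omega_{dz})$ by \eqref{metric}. Theorem \ref{embed} and \eqref{alpha} now give $[\Psi^*\omega_{dt}]=\alpha$.
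\end{proof}

\begin{remark}
The modification at $P_j$ determines a line in the fibre of $\cV_s$ over $z_j$. By the formulas above, the two graded pieces of this flag have classes $-G_j$ and $G_j-f$. Their ratio has class $c_1(\cL_j)$, and their product has class $-f$. Theorem \ref{class} is thus the monopole counterpart of the cohomological relation in \cite[Corollary 1]{MT}.
\end{remark}

\subsection{Applications}
\begin{theorem}\label{main}
Let $M$ be an ALH gravitational instanton. There are a flat three-torus $Y$ and a set $Z=\{\pm P_1,\dots,\pm P_8\}$ of sixteen distinct points such that $M$ is isomorphic, as a hyperk\"ahler manifold, to a connected component of $\cN(Y,Z)$ with its $L^2$ metric.
\end{theorem}

\begin{proof}
Choose $e$ by Lemma \ref{lattice}, and rotate the hyperk\"ahler triple to $(\omega,\Omega)$ as in Section \ref{compact}. By Lemma \ref{conic} we obtain admissible data $(S,D,\Omega,p,[\omega])$.

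By Theorems \ref{embed} and \ref{class}, $\Psi^*\omega_{dz}=\Omega$, and $\omega'=\Psi^*\omega_{dt}$ is a complete K\"ahler form which satisfies \eqref{MA} and is cohomologous to $\omega$. Let $\tau$ be given by Proposition \ref{unique}. Then $\Psi\circ\tau$ is a diffeomorphism onto a component of $\cN(Y,Z)$, and it pulls $(\omega_{dt},\omega_{dz})$ back to $(\omega,\Omega)$.
\end{proof}

\begin{corollary}\label{converse}
For all admissible data, the component $\Psi(M)$ is an ALH gravitational instanton. In particular, for every flat torus $Y$ and almost every $(P_1,\dots,P_8)\in Y^8$, the space $\cN(Y,Z)$ has an ALH component.
\end{corollary}

\begin{proof}
Apply the Cheng--Yau estimate to $\log|b|$ on the ball of radius $\frac12\operatorname{dist}(m,m_0)$ about $m$. Together with \eqref{growth} it gives $|db|\le C(1+|b|)$, so the curvature is square integrable by Proposition \ref{energy}. By \eqref{MA} the set $\{|b|\le R\}$ has volume $O(\log R)$, and \eqref{growth} then shows that the volume growth is at most linear. The manifold has one end, and among the six types in \cite{SZ24} only ALH has such growth.

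For the second assertion write $Y$ as in \eqref{metric} and $P_j=(\frac12-\beta_j,z_j)$. For almost every choice, the $z_j\in T$ are linearly independent over $\ZZ$. Let $q:T\to T/\sigma=\PP^1$ be the quotient map. Choose a line bundle $\mathcal M\not\cong q^*\cO(1)$ of degree two with $q^*\cO(2)\otimes\mathcal M^2\cong\cO(\sum z_j)$. Then $q$ and $|\mathcal M|$ embed $T$ in $\PP^1\times\PP^1$ as an anticanonical curve.

Blow up the $z_j$. The strict transform $D$ has trivial normal bundle, so it is a fibre of a rational elliptic surface $S$, and the first projection is a transverse conic bundle. The classes $2G_j-f$ span a subgroup of finite index in $Q$ and restrict to $2z_j\in T$. Hence restriction to $D$ is injective on $Q$, and all elliptic fibres are irreducible. Define $\Omega$ and $\alpha$ by \eqref{Omega} and \eqref{alpha}. These data are admissible, and they lead to the given $Y$ and $Z$.
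\end{proof}

\begin{remark}
The torus $Y$ can be read off from the end of $M$. The periods of $(\omega_{d\theta},\omega_{dz})$ are $(8\pi^2,0)$ on a fibre, and $(0,\pm8\pi^2\oint dz)$ on the tube around a loop in $D$. So the periods of $\Lambda_0$ form the lattice $8\pi^2\Lambda$. Up to scale, $Y$ is therefore the dual of the asymptotic cross-section $T^3$.
\end{remark}

\end{document}
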